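\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks, linkcolor=black, citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\newcommand{\ddb}{i\partial\bar\partial}

\title{Nonpositively curved K\"ahler manifolds with no flat factor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a compact K\"ahler manifold of general type with nonpositive sectional curvature is Kobayashi hyperbolic, which was known for surfaces by a theorem of Zheng. Its metric is in fact a limit of K\"ahler metrics of negative holomorphic sectional curvature. We also show that its universal cover has a bounded strictly plurisubharmonic exhaustion function. This implies that the universal cover carries a complete Bergman metric, and that $\chi(K)>0$ for the manifold and for the smooth models of all its subvarieties. The exhaustion function also exists on any simply connected complete K\"ahler manifold with bounded nonpositive sectional curvature and uniformly negative Ricci curvature.
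\end{abstract}

\maketitle

\section{Definitions, Terminology}

Manifolds are connected, and $n\geq 1$ is the complex dimension.

Let $(M,g,J)$ be a K\"ahler manifold, with K\"ahler form $\omega$ and Riemann tensor $R$. For real tangent vectors $x,y$, we put
\[
K(x,y):=R(x,y,y,x),\quad H(x):=K(x,Jx),\quad B(x,y):=R(x,Jx,Jy,y).
\]
These are the \emph{sectional}, \emph{holomorphic sectional} and \emph{bisectional} curvatures, not normalised. One has $B(x,y)=K(x,y)+K(x,Jy)$, and $\Ric(x,x)=\sum_j B(x,e_j)$ for any unitary basis $e_1,\dots,e_n$. We write $K\geq -1$ if this holds on orthonormal pairs.

\begin{definition}
$M$ is \emph{nonpositively curved} if $K\leq 0$. If it is moreover complete and simply connected, it is a \emph{K\"ahler--Hadamard manifold}. A compact $X$ has \emph{no flat factor} if the Euclidean de Rham factor of its universal cover $\widetilde X$ is a point.
\end{definition}

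The Euclidean factor is always some $\mathbf C^k$, since $J$ preserves parallel vector fields. The `null set' of the metric is the set $\mathcal Z$ of unit vectors $v$ with $H(v)=0$.

The `Levi form' of a smooth real function $f$ is
\[
L_f(w):=\Hess f(w,w)+\Hess f(Jw,Jw)=2\,\ddb f(w,Jw).
\]
We abbreviate plurisubharmonic to psh. A complex manifold is \emph{hyperconvex} if it has a smooth strictly psh function $u<0$ with $\{u\leq c\}$ compact for every $c<0$. Such a $u$ is bounded.

A complex manifold $M$ is \emph{hyperbolic} if its Kobayashi pseudodistance $d_M$ is a distance. For $Y$ compact, $\mathbf P(T_Y)$ is the bundle of tangent lines, and $\Omega^1_Y$ is \emph{big} if $\mathcal O(1)$ is big on $\mathbf P(T_Y)$.

\section{Statements}

We will show that a flat factor is the only obstruction to several properties which are familiar for compact quotients of bounded symmetric domains:

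\begin{theorem}\label{main}
For a nonpositively curved compact K\"ahler manifold $(X,\omega)$, the following are equivalent:
\begin{itemize}
\item[(I)] $X$ is of general type.
\item[(II)] $X$ has no flat factor.
\item[(III)] $X$ is hyperbolic.
\item[(IV)] $\omega$ is a $C^\infty$ limit of K\"ahler metrics in the class $[\omega]$ with negative holomorphic sectional curvature.
\item[(V)] $\widetilde X$ is hyperconvex.
\item[(VI)] The Bergman metric of $\widetilde X$ exists and is complete.
\item[(VII)] $\chi(X,K_X)>0$.
\end{itemize}
\end{theorem}

The equivalence of I and II is due to Zheng \cite{Zh} for real analytic metrics, and follows in general from Liu's Theorem~\ref{liu} below. By \cite{Eb}, II means that $\pi_1(X)$ has no nontrivial normal Abelian subgroup. All seven properties can thus be read off the fundamental group.

Zheng also proved in \cite{Zh} that I implies III when $n=2$. His proof goes through the theorem of Lu--Yau \cite{LY} on entire curves in surfaces, and to our knowledge the question has remained open for $n\geq 3$. Property IV is stronger than III, and seems to be new for surfaces too. In the opposite direction, the ampleness of $K_X$ follows from IV by \cite{WY}, and from III by the recent preprint \cite{OAI}, with no assumption on $K$. We use neither of these results.

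Properties V and VI are classical when the sectional curvature is negative and does not decay too fast (Greene--Wu \cite{GW}, Chen--Zhang \cite{CZ}). Gromov \cite{Gr} proved VII when $K<0$, and more generally for K\"ahler hyperbolic manifolds. For $K\leq 0$, Cao--Xavier \cite{CX} and Jost--Zuo \cite{JZ} extended the vanishing half of Gromov's theorem, which gives $\chi(X,K_X)\geq 0$ only. The strict inequality can fail for manifolds of general type with generically large fundamental group \cite{EL}.

\medskip

The proof combines the next two results. In both, a function which is strictly psh along the null directions only makes up for the missing curvature.

\begin{theorem}\label{deform}
Let $(X,\omega)$ be a compact K\"ahler manifold with $H\leq 0$. Let $\psi$ be a smooth real function with $L_\psi>0$ on the null set $\mathcal Z$. For every large $\lambda$ there is $t_0>0$ such that
\[
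\omega_t:=\omega+t\,\ddb\, e^{\lambda\psi},\qquad 0<t<t_0,
\]
is a K\"ahler metric of negative holomorphic sectional curvature.
\end{theorem}

\begin{theorem}\label{exh}
Let $M$ be a K\"ahler--Hadamard manifold with $K\geq -1$, and let $r$ be the distance to a point $o$. Let $\psi$ be a smooth real function with $|\psi|\leq 1$, $|d\psi|\leq 1$, and $|L_\psi|\leq 1$ on unit vectors. Assume that there are $\kappa,\ell\in(0,1]$ such that each unit vector $v$ satisfies at least one of the following:

(a) $L_\psi(v)\geq\kappa$.

(b) $H(\gamma'(t))\leq-\kappa$ for $-\ell\leq t\leq 0$, where $\gamma$ is the geodesic with $\gamma'(0)=v$.

\noindent Then there are $\delta,\varepsilon\in(0,1)$ and $C>1$, depending only on $\kappa$ and $\ell$, such that
\[
u:=-(r^2+\delta\psi+C)^{-\varepsilon}
\]
is strictly psh. In particular, $M$ is hyperconvex.
\end{theorem}

The device of correcting a distance function and then taking a small power of it is that of Diederich--Forn\ae ss \cite{DF} for pseudoconvex domains.

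The case $\psi=0$ shows that, in the Greene--Wu theorem on the existence of the Bergman metric under negative pinching, only the Ricci curvature needs to be negative:

\begin{corollary}\label{ricci}
Let $M$ be a K\"ahler--Hadamard manifold with $K\geq -1$ and $\Ric\leq -a\,g$ for some $a>0$. Then $M$ is hyperconvex and complete hyperbolic, and has a complete Bergman metric. These conclusions hold in particular for every K\"ahler--Hadamard manifold which is Einstein and not flat.
\end{corollary}

{\bf Subvarieties and entire curves.} Nonpositive sectional curvature is not inherited by complex submanifolds. We get nevertheless:

\begin{corollary}\label{sub}
Let $X$ be a nonpositively curved compact K\"ahler manifold with no flat factor. Let $Y$ be a projective resolution of an irreducible subvariety of $X$ of positive dimension. Then $\chi(Y,K_Y)>0$, and $\Omega^1_Y$ is big.
\end{corollary}

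For the second assertion we follow the method of Brunebarbe--Klingler--Totaro \cite{BKT}.

\medskip

\noindent The structure theorem quoted above is the following. It was conjectured by Yau, and proved by Wu--Zheng \cite{WZ} for real analytic metrics.

\begin{theorem}[Liu \cite{Liu}]\label{liu}
Let $X$ be a compact K\"ahler manifold with $B\leq 0$. There are a finite \'etale cover $X'$ of $X$ and a holomorphic fibre bundle $f:X'\to N$, where $N$ is a compact K\"ahler manifold with $K_N$ ample, or a point. Locally over $N$, the manifold $X'$ is the holomorphic and isometric product of $N$ with a flat complex torus.
\end{theorem}

Together with Theorem~\ref{main}, it determines the Kobayashi pseudodistance in every Kodaira dimension:

\begin{corollary}\label{dist}
Let $X$ be a nonpositively curved compact K\"ahler manifold, and $f:X'\to N$ as in Theorem~\ref{liu}. Then $N$ is hyperbolic and $d_{X'}=f^*d_N$. Every entire curve of $X'$ lies in a fibre of $f$. In particular, $X$ is flat if it contains a Zariski dense entire curve.
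\end{corollary}

\section{Proof of Theorems \ref{deform} and \ref{exh}.}

\begin{proof}[Proof of Theorem \ref{deform}]
Let $SX$ be the unit tangent bundle of $\omega$. For $v\in SX$ based at $p$, choose holomorphic coordinates centred at $p$ such that $\partial/\partial z_1$ is the $(1,0)$-part of $v$, and such that the first derivatives of the coefficients of $\omega=i\sum g_{j\bar k}\,dz_j\wedge d\bar z_k$ vanish at $p$. Such coordinates can be obtained from a fixed finite atlas by affine and quadratic changes lying in a compact family. The derivatives of $\psi$ at $p$ of order at most $4$ are then bounded independently of $v$.

For any K\"ahler metric, $H(v)$ is a universal positive multiple of the value at $p$ of
\[
R_{1\bar11\bar1}=-\partial_1\partial_{\bar1}g_{1\bar1}+\sum_{j,k} g^{j\bar k}\,\partial_1g_{1\bar k}\,\partial_{\bar1}g_{j\bar1}.
\]
Put $\varphi:=e^{\lambda\psi}$. For $\omega_t$, the first derivatives of the coefficients at $p$ are $O(t)$, so the sum is $O(t^2)$. Hence
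\begin{equation}\label{var}
\frac{d}{dt}\Big|_{t=0}R_{1\bar11\bar1}(\omega_t)=-\varphi_{11\bar1\bar1}(p).
\end{equation}
We have $\varphi_{11}=(\lambda^2\psi_1^2+\lambda\psi_{11})\varphi$. Differentiating twice more gives
\begin{align*}
\varphi^{-1}\varphi_{11\bar1\bar1}={}&|\lambda^2\psi_1^2+\lambda\psi_{11}|^2+2\lambda^2\psi_{1\bar1}^2+\lambda\psi_{11\bar1\bar1}\\
&+4\lambda^3\psi_{1\bar1}|\psi_1|^2+4\lambda^2\operatorname{Re}(\psi_{\bar1}\psi_{11\bar1}).
\end{align*}
Assume now that $v\in\mathcal Z$. Since $\mathcal Z$ is compact, $\psi_{1\bar1}(p)\geq c$ for some $c>0$ independent of $v$. Completing the square in $\psi_1$, the second line above is at least $-\lambda|\psi_{11\bar1}|^2/c$. Thus, at $p$,
\[
\varphi^{-1}\varphi_{11\bar1\bar1}\geq 2c^2\lambda^2-C_1\lambda,
\]
with $C_1$ independent of $v$ and of $\lambda>0$. Fix $\lambda>C_1/2c^2$.

Let $F(t,v)$ be the curvature $H(v)$ of $\omega_t$. It is smooth for $|t|$ small and $v\in SX$, and $F(0,\cdot)\leq 0$. By \eqref{var}, $\partial_tF(0,\cdot)<0$ on $\mathcal Z$. So there are an open neighbourhood $U$ of $\mathcal Z$ and $t_0>0$ with $\partial_tF<0$ on $[0,t_0]\times U$, whence $F<0$ on $(0,t_0]\times U$. On the compact set $SX\setminus U$ we have $F(0,\cdot)<0$, and this persists for $t\leq t_0$ after shrinking $t_0$.
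\end{proof}

\begin{proof}[Proof of Theorem \ref{exh}]
We fix the constants
\[
\theta:=\frac{\kappa}{4},\quad \delta:=\theta^2,\quad \alpha:=\frac{\delta\kappa}{8},\quad \mu:=\min\Big(\theta^2,\frac{\kappa\ell}{4}\Big),\quad r_0:=\frac{2}{\mu},
\]
and put $\Phi:=r^2+\delta\psi+C$, where $C>1$ will be chosen last. By Hessian comparison, $r^2$ is smooth and $\Hess r^2\geq 2g$. So, for every unit vector $w$,
\begin{equation}\label{basic}
L_{r^2}(w)\geq 4,\qquad L_\Phi(w)\geq 4-\delta\geq 3.
\end{equation}
Away from $o$, let $\nu:=\nabla r$ and $s(w):=\langle w,\nu\rangle^2+\langle w,J\nu\rangle^2\in[0,1]$.

\medskip

{\bf Claim:} At any point where $r\geq r_0$, every unit vector $w$ satisfies
\[
L_\Phi(w)\geq 4(1+\alpha)\,s(w).
\]

Proof of the Claim: write $s=s(w)$. If $s\leq 1-\delta/2$, then
\[
4(1+\alpha)s\leq 4+4\alpha-2\delta\leq 4-\delta,
\]
and \eqref{basic} suffices.

Assume thus that $s>1-\delta/2$. Neither side of the Claim changes when $w$ is rotated in its complex line. We may therefore suppose that $\langle w,\nu\rangle=0$ and $\langle w,J\nu\rangle=\sqrt s$. Then
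\begin{equation}\label{close}
|w-J\nu|^2=2(1-\sqrt s)\leq 2(1-s)\leq\theta^2.
\end{equation}

Suppose that $\nu$ satisfies (a). The quadratic form $L_\psi$ is $J$-invariant and has norm at most $1$. By \eqref{close}, $L_\psi(w)\geq L_\psi(J\nu)-2\theta\geq\kappa/2$. Hence $L_\Phi(w)\geq 4+\delta\kappa/2=4(1+\alpha)$.

Suppose that $\nu$ satisfies (b). Let $\gamma:[0,r]\to M$ be the unit speed geodesic from $o$ to our point. Let $V$ be the Jacobi field along $\gamma$ with $V(0)=0$ and $V(r)=w$. Since $w\perp\nu$,
\[
\Hess r(w,w)=\int_0^r\big(|V'|^2-K(\gamma',V)\big)\,dt,
\]
and both terms of the integrand are nonnegative. We look only at the interval $I:=[r-\ell,r]$, on which $H(\gamma')\leq-\kappa$.

If $\int_I|V'|^2\geq\theta^2$, then $\Hess r(w,w)\geq\mu$. Otherwise $\int_I|V'|\leq\theta$, by Cauchy--Schwarz. As $J\gamma'$ is parallel, \eqref{close} then gives $|V-J\gamma'|\leq 2\theta$ on $I$. Now $y\mapsto(-K(\gamma',y))^{1/2}$ is a seminorm, bounded by $|y|$. So on $I$,
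\[
(-K(\gamma',V))^{1/2}\geq(-H(\gamma'))^{1/2}-2\theta\geq\sqrt\kappa-\frac{\kappa}{2}\geq\frac{\sqrt\kappa}{2},
\]
and again $\Hess r(w,w)\geq\kappa\ell/4\geq\mu$. In both cases $\Hess r^2(w,w)\geq 2r\mu\geq 4$. Since $\Hess r^2(Jw,Jw)\geq 2$, we get $L_\Phi(w)\geq 6-\delta\geq 4(1+\alpha)$. The Claim is proved.

\medskip

For a unit vector $w$, put $G(w):=d\Phi(w)^2+d\Phi(Jw)^2$. Where $r\geq r_0$, we have $\sqrt{G(w)}\leq 2r\sqrt{s(w)}+1$. Where $r\leq r_0$, we have $\sqrt{G(w)}\leq 2r_0+1=:r_1$. Moreover $L_\Phi(w)\geq 1+\alpha$ everywhere, by \eqref{basic}. Combined with the Claim, this gives on all of $M$
\begin{equation}\label{grad}
G(w)\leq\frac{(r+r_1)^2}{1+\alpha}\,L_\Phi(w).
\end{equation}
Let $\varepsilon:=\alpha/2$. Since $1+\varepsilon<1+\alpha$, we can choose $C>1$ so that
\[
\frac{1+\varepsilon}{1+\alpha}\,(r+r_1)^2<r^2+C-1\qquad\text{for all } r\geq 0.
\]
The right-hand side is at most $\Phi$. By \eqref{grad}, the function $u=-\Phi^{-\varepsilon}$ then satisfies
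\[
L_u(w)=\varepsilon\,\Phi^{-\varepsilon-2}\big(\Phi\,L_\Phi(w)-(1+\varepsilon)\,G(w)\big)>0.
\]
Finally $u<0$, and $u\to 0$ as $r\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{main} and of the Corollaries.}

We start with a pointwise inequality. It is elementary, and we do not claim it as new (compare the curvature arguments of \cite{Zh}).

\begin{lemma}\label{CS}
If $K\leq 0$, then $B(x,y)^2\leq H(x)H(y)$ for all $x,y$. In particular, $H(x)=0$ implies $\Ric(x,x)=0$.
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the symmetric bilinear form on real $2$-vectors given by $\mathcal R(x\wedge y,z\wedge w):=R(x,y,w,z)$. The metric being K\"ahler, the kernel of $\mathcal R$ contains all the $z\wedge w-Jz\wedge Jw$. It thus contains $y\wedge Jx-x\wedge Jy$. From
\[
(x+ty)\wedge J(x-ty)=x\wedge Jx-t^2\,y\wedge Jy+t\,(y\wedge Jx-x\wedge Jy)
\]
we get, for all real $t$,
\[
0\geq K\big(x+ty,J(x-ty)\big)=H(x)-2t^2B(x,y)+t^4H(y).
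\]
As $H\leq 0$ and $B\leq 0$, this reads $2t^2|B(x,y)|\leq|H(x)|+t^4|H(y)|$. Optimising in $t$ gives the inequality. The last assertion follows from $\Ric(x,x)=\sum_jB(x,e_j)$.
\end{proof}

\begin{proposition}\label{ample}
Let $X$ be a nonpositively curved compact K\"ahler manifold with no flat factor. Then $K_X$ is ample, and $X$ has properties IV and V.
\end{proposition}

\begin{proof}
The torus in Theorem~\ref{liu} is a point, so $K_X$ is ample. Let $\rho$ be the Ricci form of $\omega$. The class of $-\rho$ contains a K\"ahler form $\omega_0$, and by the $\partial\bar\partial$-lemma
\[
\omega_0=-\rho+\ddb\psi
\]
for a smooth real function $\psi$. For $v\in\mathcal Z$, Lemma~\ref{CS} gives $\rho(v,Jv)=0$. Hence $L_\psi(v)=2\omega_0(v,Jv)>0$, and IV follows from Theorem~\ref{deform}.

Multiplying $g$, and then $\psi$, by positive constants, we may assume that $K\geq -1$ and that $\psi$ satisfies the three bounds of Theorem~\ref{exh}. Choose $\kappa_1\in(0,1]$ such that the open set $U:=\{v\in SX: L_\psi(v)>\kappa_1\}$ contains $\mathcal Z$. On the compact set $SX\setminus U$ we have $H\leq-2\kappa$, for some $\kappa\in(0,\kappa_1]$. By uniform continuity of the geodesic flow, there is $\ell\in(0,1]$ such that (b) holds on $SX\setminus U$, while (a) holds on $U$. Theorem~\ref{exh}, applied to $\widetilde X$ and to the lift of $\psi$, gives V.
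\end{proof}

The next lemma is a standard application of $L^2$ estimates (compare \cite{GW,CZ}).

\begin{lemma}\label{jets}
Let $(M,\eta)$ be a complete K\"ahler manifold of dimension $m$. Let $u$ be a bounded smooth psh function on $M$, strictly psh at a point $p$. Then every $1$-jet of a holomorphic $m$-form at $p$ is the jet of an $L^2$ holomorphic $m$-form on $M$.
\end{lemma}

\begin{proof}
We use H\"ormander's theorem in the following form \cite[\S5]{De}. Let $\varphi$ be psh with $\ddb\varphi\geq b\,\eta$, where $b\geq 0$ is continuous. Let $\beta$ be a $\bar\partial$-closed $(m,1)$-form with $\int b^{-1}|\beta|^2e^{-\varphi}<\infty$. Then $\beta=\bar\partial h$ with $\int|h|^2e^{-\varphi}<\infty$.

Take a coordinate ball centred at $p$ on which $u$ is strictly psh. Let $\tau\geq 0$ be smooth, compactly supported in the ball, and equal to $1$ near $p$. Let $\sigma$ be a holomorphic $m$-form on the ball with the given jet. For $A$ large, the function
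\[
\varphi:=Au+(m+1)\,\tau\log|z|^2
\]
is psh, and $\ddb\varphi\geq\eta$ near the support of $\tau$. We solve $\bar\partial h=\bar\partial(\tau\sigma)$ as above. Near $p$, the form $h$ is holomorphic and $|h|^2|z|^{-2m-2}$ is integrable, so $h$ vanishes to order at least $2$ at $p$. Since $\varphi$ is bounded above, $h$ is $L^2$. The form $\tau\sigma-h$ is the one required.
\end{proof}

By \cite{Ko59}, the Bergman metric exists as soon as the conclusion of Lemma~\ref{jets} holds at every point.

\begin{proof}[Proof of Corollary \ref{sub}]
Let $\pi:Y\to Y_0\subset X$ be the resolution, and $m:=\dim Y$.

We first prove that $\chi(Y,K_Y)>0$. Let $\widehat Y$ be a connected component of $Y\times_X\widetilde X$. It is a Galois cover of $Y$, with group $\Gamma$ say, and has a holomorphic map $\widehat\pi$ to $\widetilde X$ which is an immersion on a dense open set. Equip $\widehat Y$ with the lift $\eta$ of a K\"ahler metric on $Y$, and let $\mathcal H^{p,q}$ be its space of $L^2$ harmonic $(p,q)$-forms. The Hodge star identifies $\mathcal H^{m,q}$ with $\mathcal H^{m-q,0}$. Atiyah's $L^2$ index theorem \cite{At} thus gives
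\[
\chi(Y,K_Y)=\sum_{q=0}^m(-1)^q\dim_\Gamma\mathcal H^{m-q,0},
\]
and the von Neumann dimension $\dim_\Gamma$ of a nonzero space is positive.

The terms with $q>0$ vanish, by the argument of \cite{Gr,CX,JZ}, which we recall. The function $\sqrt{1+r^2}$ has positive definite Hessian and bounded differential on $\widetilde X$. Its pullback $F$ by $\widehat\pi$ is thus psh, strictly so on a dense open set, and $|dF|_\eta$ is bounded. Let $\sigma\in\mathcal H^{p,0}$ with $p<m$. Since $\eta$ is complete, $\sigma$ is closed, and there are cut-off functions $\tau_k\geq 0$ tending to $1$ with $|d\tau_k|\leq 1/k$. By Stokes' formula,
\[
\int_{\widehat Y}\tau_k\,\ddb F\wedge i^{p^2}\sigma\wedge\bar\sigma\wedge\eta^{m-p-1}=O\big(\|\sigma\|^2/k\big).
\]
The integrand is nonnegative. Letting $k\to\infty$, we find that $\sigma=0$ wherever $F$ is strictly psh, and so everywhere.

On the other hand, $\widetilde X$ is hyperconvex by Proposition~\ref{ample}. Lemma~\ref{jets}, applied to $u\circ\widehat\pi$, shows that $\mathcal H^{m,0}\neq 0$. Hence $\chi(Y,K_Y)>0$.

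\medskip

We next prove that $\Omega^1_Y$ is big. Since $K_X$ is ample, $\int_{Y_0}(-\rho)^m>0$. As $-\rho\geq 0$, there is a smooth point $y$ of $Y_0$ such that $\Ric$ is negative definite on $T:=T_yY_0$. By Lemma~\ref{CS}, $H<0$ on the unit sphere of $T$.

As in \cite{BKT}, let $v$ maximise $H$ on this sphere. The vanishing of the first variation says that $\mathbf Cv$ and its orthogonal complement in $T$ are also orthogonal for the form $B(v,\cdot)$. Let $w$ be a unit vector in this complement. Averaging the inequality $H(v+\zeta w)\leq(1+|\zeta|^2)^2H(v)$ over $\arg\zeta$, we get
\[
H(v)+4|\zeta|^2B(v,w)+|\zeta|^4H(w)\leq(1+|\zeta|^2)^2H(v).
\]
Letting $\zeta\to 0$ gives $B(v,w)\leq H(v)/2<0$. Thus $B(v,\cdot)$ is negative definite on $T$.

Let $\Theta$ be the curvature form of the metric induced by $g$ on $\mathcal O(1)$ over $\mathbf P(T_X)$. At a point $[v']$, it is the sum of a positive definite form in the vertical directions and of a positive multiple of $-B(v',\cdot)$ in the horizontal ones. So $\Theta\geq 0$. Let $P\subset\mathbf P(T_X)$ be the closure of $\mathbf P(T_{Y_0^{\rm reg}})$. The form $\Theta$ is positive definite on the tangent space of $P$ at $[v]$, since this space projects to $T$. Hence $\mathcal O(1)|_P$ is nef and big.

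The differential of $\pi$ defines a birational map $\mathbf P(T_Y)\dashrightarrow P$. On a common resolution, it also gives a nonzero morphism from the pullback of $\mathcal O(1)|_P$ to that of $\mathcal O_{\mathbf P(T_Y)}(1)$. The latter is therefore big.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume II. Proposition~\ref{ample} gives I, IV and V. The Ahlfors--Schwarz lemma shows that IV implies III (see \cite{Ko98}). By V and Lemma~\ref{jets}, the Bergman metric of $\widetilde X$ exists. It is invariant under $\pi_1(X)$, hence complete, which is VI. Finally, VII is the case $Y=X$ of Corollary~\ref{sub}.

Assume now that $\widetilde X=\mathbf C^k\times M'$ with $k>0$. Then $X$ contains entire curves, so III and IV fail. A bounded psh function is constant on $\mathbf C^k$, so V fails. By Fubini's theorem, $\widetilde X$ has no nonzero $L^2$ holomorphic $n$-form, so VI fails. The Chern forms of $\widetilde X$ are pulled back from $M'$, so all the Chern numbers of $X$ vanish. In particular $\chi(X,K_X)=0$, and the semipositive line bundle $K_X$ is not big. Thus VII and I fail too.
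\end{proof}

\begin{proof}[Proof of Corollary \ref{ricci}]
For a unit vector $v$, Lemma~\ref{CS} gives
\[
a\leq\sum_j|B(v,e_j)|\leq n\,|H(v)|^{1/2},
\]
that is, $H(v)\leq-a^2/n^2$. As $g$ is complete, $M$ is complete hyperbolic by the Ahlfors--Schwarz lemma. Theorem~\ref{exh} applies with $\psi=0$, $\kappa=a^2/n^2$ and $\ell=1$, so $M$ is hyperconvex. Its Bergman metric exists by Lemma~\ref{jets}, and the Bergman metric of any hyperconvex manifold is complete \cite{Ch}.

If $M$ is Einstein and not flat, we may scale the metric so that $\Ric=-g$. Since $K\leq 0$, we then have $K(x,y)\geq\Ric(x,x)=-1$ on orthonormal pairs.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dist}]
The manifold $N$ is locally a Riemannian factor of $X'$, and so is nonpositively curved. It is hyperbolic by Theorem~\ref{main}. The distance decreasing property gives $d_{X'}\geq f^*d_N$. Conversely, the universal cover of $X'$ is $\mathbf C^k\times\widetilde N$, so every holomorphic disc in $N$ lifts to $X'$. As $d_{X'}$ vanishes on the fibres of $f$, lifting the discs of a chain one at a time gives $d_{X'}\leq f^*d_N$. The assertions on entire curves follow, since $N$ contains none.
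\end{proof}

\section{Examples: The Hypotheses of Theorems \ref{main} and \ref{exh}.}

\noindent The first two examples show that `sectional' cannot be weakened to `bisectional' in our statements.

\begin{example}
Broder--Campana \cite[Theorem 2.8]{BC} construct canonically polarised submanifolds of Abelian varieties which contain any prescribed simple Abelian variety as a divisor. They have $B\leq 0$ and are not hyperbolic. By Theorem~\ref{main}, none of them carries a nonpositively curved K\"ahler metric. This was deduced from Zheng's theorem in \cite[Proposition 6.2]{BC}, for surfaces.
\end{example}

\begin{example}
Let $X$ be a smooth divisor in a simple Abelian variety of dimension $n+1\geq 3$. It is canonically polarised and has $B\leq 0$. The line bundle $\mathcal O(1)$ on $\mathbf P(T_X)$ is pulled back from $\mathbf P^n$, and $n<2n-1$. So $\Omega^1_X$ is not big. By Corollary~\ref{sub}, $X$ does not even embed in a nonpositively curved compact K\"ahler manifold of general type.
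\end{example}

\begin{example}
The nonpositively curved metric has to be K\"ahler. Suitable smooth toroidal compactifications of ball quotients are of general type, and carry Riemannian metrics with $K\leq 0$ by Hummel--Schroeder \cite{HS}. Their boundary components are Abelian varieties.
\end{example}

\begin{example}
The term $\delta\psi$ in Theorem~\ref{exh} cannot be omitted, even for $n=1$. Take a curve of genus $2$ with a nonpositively curved metric containing a flat cylinder, and choose $o$ in a flat strip of the universal cover. In this strip, the Laplacian of $-(r^2+C)^{-\varepsilon}$ has the sign of $C-\varepsilon r^2$. It is thus negative far from $o$, whatever the positive constants $C$ and $\varepsilon$.
\end{example}

\section{Remarks on K\"ahler hyperbolicity}

\noindent Property IV cannot be improved to negative bisectional curvature, nor bigness to ampleness in Corollary~\ref{sub}: a product of two curves of genus at least $2$ satisfies our assumptions, and its cotangent bundle is not ample.

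Such a product is however K\"ahler hyperbolic in the sense of \cite{Gr}: some K\"ahler form has a bounded primitive on the universal cover. Gromov showed that this property implies $(-1)^{n-p}\chi(X,\Omega^p_X)>0$ for $0\leq p\leq n$. Theorem~\ref{main} gives the cases $p=0$ and $p=n$ without producing such a primitive. Our proof only improves on the Euclidean lower bound for the Levi form of $r^2$ near the radial complex line, and gives nothing in the other directions. We thus do not know the answer to the following:

\begin{question}
Is every nonpositively curved compact K\"ahler manifold with no flat factor K\"ahler hyperbolic? Does it at least satisfy $(-1)^{n-p}\chi(X,\Omega^p_X)>0$ for $0<p<n$?
\end{question}

\end{document}
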